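\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\newtheorem{acor}[athm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{construction}[lem]{Construction}
\newtheorem*{rem*}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fe}{\mathfrak e}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\BG}{\overline{B\Gamma}_2}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\gv}{gv}
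\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\title{On the homology of surface diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the two Godbillon--Vey classes identify the third integral homology of the discrete group of compactly supported smooth diffeomorphisms of the plane with $\R^2$. This determines the first non-trivial homotopy group of Haefliger's classifying space in codimension two. It also shows that the second Miller--Morita--Mumford class is non-zero on flat surface bundles, solving a problem of Kotschick and Morita. The proof combines a smooth version of Mather's infinite iteration argument with a Newton iteration for cycles.
\end{abstract}
\maketitle

\section*{Introduction}

Many calculations of the homology of large transformation groups rest on one idea. Mather \cite{Ma71} proved that the compactly supported homeomorphisms of $\R^n$ form an acyclic group by repeating a cycle in an infinite sequence of shrinking balls. By work of Thurston \cite{Th}, the homeomorphism group of a closed hyperbolic surface therefore has the homology of its mapping class group, whose stable rational cohomology is $\Q[\kappa_1,\kappa_2,\ldots]$ by Madsen and Weiss \cite{MW}. Palmer and Wu \cite{PW} gave an abstract form of Mather's argument and used it to compute the homology of many big mapping class groups.

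For diffeomorphisms the infinite repetition is not smooth, and the answer changes. Morita \cite{Mo} showed that $\kappa_i$ vanishes rationally on smooth flat surface bundles for $i\geq3$. Kotschick and Morita showed that all powers of $\kappa_1$ survive, and asked about $\kappa_2$ \cite[Problem 4]{KM}. Nariman \cite{Na17} reformulated their problem in terms of the cube of the Euler class of codimension-two foliations. The class $\kappa_2$ survives in continuous cohomology by \cite{vE}, where the original problem is recorded as open. The obstruction lies in the third homology of the discrete group $\Diff_c(\R^2)$. The Godbillon--Vey classes give lower bounds for third homology groups of this kind \cite{Ra,Bo}. In this paper we prove the matching upper bound.

\subsection*{Results.}
Diffeomorphisms are $C^\infty$ and preserve orientation. Groups are discrete, and homology is integral unless stated otherwise. We write $\Map_c(\Sigma)$ for the group of compactly supported diffeomorphisms of $\Sigma$ up to compactly supported isotopy. Our first result says which stable classes survive on flat bundles. Let $\Sigma_\infty$ be the Loch Ness monster surface.

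\begin{athm}\label{A}
The kernel of
\[
\Q[\kappa_1,\kappa_2,\ldots]=H^*(\Map_c(\Sigma_\infty);\Q)\longrightarrow H^*(\Diff_c(\Sigma_\infty);\Q)
\]
is the ideal $(\kappa_3,\kappa_4,\ldots)$. For every sufficiently large $g$ there is a flat bundle of closed genus $g$ surfaces over a closed oriented $4$-manifold with $\kappa_2\neq0$.
\end{athm}

This follows from our main theorem. Integrating the classes $h_1c_1^2$ and $h_1c_2$ of the horizontal foliation over the fibres of a flat bundle gives a homomorphism $\gv\colon H_3(\Diff_c(\Sigma))\to\R^2$.

\begin{athm}\label{B}
We have $H_1(\Diff_c(\R^2))=H_2(\Diff_c(\R^2))=0$, and
\[
\gv\colon H_3(\Diff_c(\R^2))\longrightarrow\R^2
\]
is an isomorphism.
\end{athm}

\begin{rem*}
The point of the theorem is degree three. Degree one is due to Thurston \cite{Th}. Degree two is the range predicted by the Haefliger--Thurston conjecture (see \cite{Na22}); we prove it on the way because we need it with estimates.
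\end{rem*}

\subsection*{Foliations.}
Let $B\Gamma_2^+$ classify smooth co-oriented Haefliger structures of codimension two, and let $\BG$ be the homotopy fibre of the normal bundle map $B\Gamma_2^+\to BSO(2)$. Let $F(\Sigma)$ be the homotopy fibre of the map between the classifying spaces of $\Diff_c(\Sigma)$ with the discrete and the $C^\infty$ topology. The Mather--Thurston theorem \cite{Th,Ma11} says that $F(\Sigma)$ has the homology of a space of compactly supported sections of a bundle over $\Sigma$ with fibre $\BG$. The space $\BG$ is $3$-connected \cite{Th}.

\begin{acor}\label{C}
The space $\BG$ is $4$-connected, and $(h_1c_1^2,h_1c_2)\colon\pi_5(\BG)\to\R^2$ is an isomorphism. Every oriented plane bundle over a complex of dimension at most $7$ is the normal bundle of a smooth Haefliger structure.
\end{acor}

\begin{proof}
By Smale's theorem \cite{Sm}, $F(\R^2)\simeq B\Diff_c(\R^2)$. This has the homology of the simply connected space $\Omega^2\BG$, so the first statement follows from Theorem \ref{B} and the Hurewicz theorem. The primary obstruction to a section over $BSO(2)$ is the transgression of the fundamental class of $\BG$. That class is $(h_1c_1^2,h_1c_2)$, which extends to $B\Gamma_2^+$. So there is a section over the $7$-skeleton $\mathbb{CP}^3$.
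\end{proof}

The bound $7$ is sharp, since the fourth power of the Euler class vanishes rationally by Bott's vanishing theorem.

\subsection*{Results for arbitrary surfaces.}
The next statement includes surfaces of infinite type.

\begin{acor}\label{D}
Let $\Sigma$ be a connected oriented surface without boundary, other than the sphere or the torus. Then $\Diff_c(\Sigma)\to\Map_c(\Sigma)$ is an isomorphism on $H_1$ and $H_2$ and a surjection on $H_4$, and
\[
H_3(\Diff_c(\Sigma))\cong H_3(\Map_c(\Sigma))\oplus\R^2 .
\]
\end{acor}

\begin{proof}
By Corollary \ref{C} the section space is $2$-connected, and the inclusion of a disc induces an isomorphism on its $\pi_3$. So $\widetilde H_i(F(\Sigma))=0$ for $i\le2$, and $\gv$ is an isomorphism on $H_3(F(\Sigma))$. Hence $H_3(F(\Sigma))\to H_3(\Diff_c(\Sigma))$ is split injective. Now apply the Serre spectral sequence. Its base is $B\Map_c(\Sigma)$, because the components of the topological group $\Diff_c(\Sigma)$ are weakly contractible \cite{EE,ES}.
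\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The ideal lies in the kernel by \cite{Mo}. By Corollary \ref{D} there are rational homology classes $x_1,x_2$ of $\Diff_c(\Sigma_\infty)$, of degrees $2$ and $4$, with $\kappa_1(x_1)=\kappa_2(x_2)=1$ and $\kappa_1^2(x_2)=0$. Form the cross product of $i$ copies of $x_1$ and $j$ copies of $x_2$ on disjoint compact subsurfaces. The $\kappa$ classes are additive over these subsurfaces. So $\kappa_1^i\kappa_2^j$ takes the value $i!j!$ on this product, and all other monomials in $\kappa_1,\kappa_2$ vanish on it. The last statement follows from Corollary \ref{D} for closed surfaces, the non-vanishing of $\kappa_2$ in large genus, and Thom's realisation theorem.
\end{proof}

\subsection*{Strategy.}
Shrinking a diffeomorphism increases its higher derivatives. An infinite product of shrunken diffeomorphisms is nevertheless smooth if the factors converge to the identity fast enough. We use this to assign a homology class to every rapidly convergent infinite cycle. This replaces the infinite iteration of \cite{Ma71} and \cite[\S2]{PW}. Related uses of infinite products occur in \cite{Ts} for $C^1$ homology and in \cite{Av} for distortion.

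It then remains to make a given cycle converge rapidly to zero within its homology class. We do this by a Newton iteration with smoothing, in the manner of Nash and Moser, whose linearised problem is Gelfand--Fuks homology. In degree three the error terms include products of a very small $2$-cycle with a diffeomorphism that does not become smaller. We factor that diffeomorphism into plane waves. A wave commutes with compression along its crests, which leaves room for the infinite iteration.

\subsection*{Outline.}
Notation and standard facts are collected in \S\ref{s:bg}. In \S\ref{s:sum} we construct the infinite sums and reduce Theorem \ref{B} to Propositions \ref{fill} and \ref{approx}. In \S\ref{s:newton} we reduce the first of these to a single Newton step. That step and Proposition \ref{approx} are proved in \S\ref{s:step}. Appendix \ref{app} proves the quantitative form of perfectness that is used throughout.

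\section{Background}\label{s:bg}

\subsection{Norms and chains}
Put $G=\Diff_c(\R^2)$ and $K_L=[-L,L]^2$. Let $|v|_r$ be the supremum of the operator norm of $D^rv$, and let $\|v\|_r=\max_{i\le r}|v|_i$. For a diffeomorphism $g$, the symbols $|g|_r$ and $\|g\|_r$ refer to $g-\id$. Constants $C,C_r$ may change from line to line. We use the standard interpolation and composition estimates (cf.\ \cite[II.2]{Ha}): for $i\le r$ and $\|f\|_1,\|g\|_1\le\frac12$,
\begin{gather}
\|v\|_i\le C_r\|v\|_0^{1-i/r}\|v\|_r^{i/r},\qquad \|f^{-1}\|_r\le C_r\|f\|_r,\label{interp}\\
\|fg\|_r\le\|f\|_r+\|g\|_r+C_r(\|f\|_1\|g\|_r+\|f\|_r\|g\|_1).\label{comp}
\end{gather}
By induction, $\|g_1\cdots g_n\|_r\le C_r\sum\|g_i\|_r$ if $\sum\|g_i\|_1\le\frac14$, with $C_r$ independent of $n$. If $\gamma$ ranges over diffeomorphisms with $|\gamma|_1\le\frac12$ and $|\gamma|_r$ bounded for each $r\geq1$, then
\begin{equation}\label{conj}
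\|\gamma g\gamma^{-1}\|_r\le C_r\|g\|_r,\qquad C_r^{-1}\|g\|_r\le\|\gamma\circ g-\gamma\|_r\le C_r\|g\|_r .
\end{equation}

\begin{prop}[Appendix \ref{app}]\label{perfect}
There are constants $k_0,\eta,C,C_r$ with the following property. If $g\in G$ and $n\|g\|_5\le\eta$ for an integer $n\geq1$, then $g$ is a product of $k_0$ commutators of elements $h$, supported within distance $C$ of the support of $g$, with $\|h\|_r\le C_r(n^{-1}+n\|g\|_r)$ for all $r\geq5$.
\end{prop}

We use the normalised bar complex. A simplex is a tuple $(g_0,\ldots,g_k)$ up to right multiplication, and its \emph{edges} are the $g_ig_j^{-1}$. The norms of a chain are the maxima of those of its edges, and its support is the union of their supports. Its \emph{mass} is the sum of the absolute values of its coefficients.

Write $\gamma c$ for the conjugate of a chain $c$ by $\gamma$. The \emph{prism}
\[
\gamma\times(g_0,\ldots,g_k)=\sum_i(-1)^i(g_0,\ldots,g_i,\gamma g_i,\ldots,\gamma g_k)
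\]
satisfies $\partial(\gamma\times c)=\gamma c-c-\gamma\times\partial c$. For a cycle $m$ we have
\begin{equation}\label{prism}
(\gamma\gamma')\times m\equiv\gamma\times\gamma'm+\gamma'\times m
\end{equation}
modulo the boundary of the analogous double prism. If $\gamma$ commutes with the edges of $m$, then $\gamma\times m$ is, up to sign, the cross product of $m$ with the $1$-cycle $\gamma$.

\begin{defn}
A \emph{wave} of \emph{frequency} $\xi\geq0$ and \emph{amplitude} $|t|$ is a diffeomorphism $A\gamma_0A^{-1}$, where $\gamma_0(x,y)=(x,y+t\sin(\xi y+\phi))$ and $A\in SL_2(\R)$ has norm at most $2$.
\end{defn}

\subsection{The Godbillon--Vey cocycle}\label{ss:gv}
Let $W$ be the Lie algebra of formal vector fields in two variables. By Gelfand and Fuks, its continuous cohomology vanishes in degrees $1$ to $4$, and in degree $5$ it has as a basis the pair of standard cocycles $\omega_0=(h_1c_1^2,h_1c_2)$ \cite[\S2.2]{Fu}. For compactly supported fields, with $j_x$ the Taylor series at $x$, put
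\[
\omega(u,v,w)=\int_{\R^2}\omega_0(\partial_1,\partial_2,j_xu,j_xv,j_xw)\,dx\in\R^2 .
\]
This is a Lie algebra cocycle, involving only first and second derivatives.

If the edges of a simplex $\sigma$ have $|\cdot|_1<\frac12$, then $g_t=\sum t_ig_i$ is a singular simplex in $G$, and this construction commutes with right multiplication. Put $\alpha_\sigma=dg_t\circ g_t^{-1}$ and $\gv(\sigma)=\frac16\int_{\Delta^3}\omega(\alpha_\sigma,\alpha_\sigma,\alpha_\sigma)$. This is the usual formula for the fibre integral of the secondary classes. It is a cocycle, invariant under orientation-preserving affine conjugation.

After a change of variables, $\gv(\sigma)$ is the integral over $x\in\R^2$ of a smooth function of the first and second derivatives of the $g_i$ at $x$. The integrand vanishes where these agree for two of the $g_i$. So $\gv$ is additive over disjoint supports. On simplices supported in $K_L$ and bounded in $C^3$, it is Lipschitz for $\|\cdot\|_3$ with constant $CL^2$. The same integral defines $\gv(\gamma\times m)$ for a wave $\gamma$ with $|\gamma|_1$ small, and this depends only on $\gamma$ near the support of $m$.

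Since $G$ is weakly contractible \cite{Sm}, its singular complex modulo right multiplication computes its homology as a discrete group. Conjugating by a dilation, subdividing and straightening, we can represent any homology class by a cycle with support in a given $K_L$ and with $\|\cdot\|_r$ as small as we like, for a given $r$.

\subsection{Families of chains}
We will work with groups $H(T)$ of germs of families $(g_t)_{t\in T}$ in $G$, along a filter on an index set $T$, defined by estimates uniform in $t$. A family of chains is \emph{in $H$} if the family of all its edges satisfies these estimates.

Suppose that a family of cycles in $H$ has bounded mass. Then $T$ splits into finitely many parts $T'$ on which the coincidences among the simplices and their faces follow a constant pattern. On each part the family is a cycle of the group $H(T')$. The same applies to relative cycles, and we make such partitions without comment.

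\begin{construction}\label{contraction}
Suppose that $H_q(H(T))=0$ for all $T$ and $0<q<k$. Let $X$ be a family of sets of simplices in $H$, closed under faces. Put $D=0$ in degree zero. For $0<q<k$ in turn, use the $q$-simplices of $X$ as an index set, and choose chains $D\sigma$ in $H$ of bounded mass with $\partial D\sigma=\sigma-D\partial\sigma$. We call $D$ a \emph{contraction}. For $k$-simplices, the chains $\hat\sigma=\sigma-D\partial\sigma$ are cycles of bounded mass, and every $k$-cycle $\sum\pm\sigma$ equals $\sum\pm\hat\sigma$.
\end{construction}

\section{A smooth infinite iteration argument}\label{s:sum}

We construct the infinite sums in \S\ref{ss:general} (Proposition \ref{integral}) and apply them to $G$ in \S\ref{ss:application}.

\subsection{The general argument}\label{ss:general}
A \emph{weighted set} is a set $S$ with a function $\lambda\colon S\to[1,\infty)$. Families over $S$ are taken as germs for $\lambda\to\infty$. When countably many bounds are imposed on a germ, they must hold on one set $\{\lambda\geq\lambda_0\}$. Write $f\ll w$ if $f/w^l$ is bounded for every $l$, and call $f$ \emph{negligible} if $f\ll1/\lambda$.

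Given countably many negligible functions $f_i\geq0$, there is a negligible $w\geq2^{-\lambda}$ with $f_i\ll w$ for all $i$: take $w=2^{-\lambda}+\sum c_{il}f_i^{1/l}$ with sufficiently small $c_{il}>0$. We call such a $w$ \emph{slow} for the $f_i$.

\begin{defn}
A family in $G$ is \emph{negligible} if all its norms are negligible and its supports are uniformly bounded. It is \emph{thin} if moreover its supports lie in $\{|x|\le\rho\}$ for a negligible \emph{width} $\rho$, and \emph{pointlike} if they lie in $K_\rho$. Let $\cG(S)$ and $\cG^\circ(S)$ be the groups of thin and of pointlike families.
\end{defn}

\begin{lem}\label{G-perfect}
Let $w>0$ be negligible. A family with all norms $\ll w$ is a product of commutators of such families, supported within distance $w$ of its support. In particular, $\cG(S)$ and $\cG^\circ(S)$ are perfect. If $H_2(\cG(S))=0$ for all $S$, then $H_2(\cG^\circ(S))=0$ for all $S$.
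\end{lem}

\begin{proof}
Dilate by $C/w$ and apply Proposition \ref{perfect}, with $1/n$ slow for the norms with respect to the weight $1/w$. Then dilate back. For the last statement, take a pointlike cycle and let $w$ be slow for its norms and for $\rho$. Conjugation by $(x,y)\mapsto(x,y/w)$ gives a thin cycle for the weight $1/w$. A filling of it conjugates back to a pointlike filling.
\end{proof}

We use Mather's trick in the following form. Let $H$ be perfect and $\alpha\in H_k(H)$ with $k\in\{2,3\}$. By the K\"unneth formula, the diagonal sends $\alpha$ to $\alpha\times1+1\times\alpha$. We may lift $\alpha$ to a finitely generated subgroup $H'$ in which this identity already holds. Let $f_0,g,f_1$ be homomorphisms from $H'$ to some group, such that $g$ commutes with $f_0$ and $f_1$, and $f_0g$ is conjugate to $gf_1$. Then $f_{0*}\alpha+g_*\alpha=g_*\alpha+f_{1*}\alpha$, so
\begin{equation}\label{trick}
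f_{0*}\alpha=f_{1*}\alpha .
\end{equation}
In each application we have a row of disjoint copies of $H'$. The maps $f_0$ and $f_1$ give the first and last copies, $g$ is the product of the others, and the conjugating element moves each copy to the next.

Let $\delta_1$ and $\delta_2$ be the linear maps that halve $x$ and $y$ respectively.

\begin{lem}\label{shift}
Let $k\in\{2,3\}$. The map $H_k(\cG^\circ(S))\to H_k(\cG(S))$ is surjective, and relatively compact families in $GL_2^+(\R)$ act trivially on $H_k(\cG^\circ(S))$. Hence $\delta_1$ and $\delta_2$ act trivially on $H_k(\cG(S))$.
\end{lem}

\begin{proof}
Given a class, take $H'\subset\cG(S)$ as above, of width $\rho>0$. Let $w$ be slow for $\rho$ and the norms of the generators. Put $n=\lceil w/\rho\rceil$ and $\Phi(x,y)=(x+3\rho,w^{1/n}y)$. The conjugates of $H'$ by $\Phi^0,\ldots,\Phi^n$ are uniformly negligible and have disjoint supports in a rectangle $[-7w,7w]\times[-C,C]$. On bounded sets all norms of $\Phi-\id$ are $\ll w$. Cutting it off outside the rectangle, at scale $w$ in $x$ and scale $1$ in $y$, therefore gives an element of $\cG(S)$. The last copy is pointlike, so \eqref{trick} proves surjectivity.

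A relatively compact family of matrices is a finite product of families $\exp X$, where $X$ is bounded and kills a coordinate vector $v$. For such a family and $H'\subset\cG^\circ(S)$, repeat the argument with $\Phi(p)=\exp(X/n)p+C\rho v$, cut off at scale $w$ in both variables. The last copy is a translate of the conjugate of $H'$ by $\exp X$. The case $X=0$ removes the translation.
\end{proof}

\begin{defn}
A map $T\to S$ of weighted sets, with fibres $T_s$, is \emph{summable} if $\sum_{t\in T_s}\lambda(t)^{-C}\le\lambda(s)^{-1}$ for some $C$ and all $s$ of large weight.
\end{defn}

Summable maps compose, and fibrewise sums of negligible functions are negligible. A \emph{placement} consists of a negligible $w\geq2^{-\lambda}$ on $T$ and numbers $a_t$, such that the intervals $[a_t-w_t,a_t+w_t]$ for $t\in T_s$ are disjoint and lie in a negligible interval around $0$. Placements exist for every such $w$. On families whose norms and width are $\ll w$, a placement defines a homomorphism to $\cG(S)$: translate each $g_t$ by $(a_t,0)$ and multiply over $T_s$. The product is smooth, since the supports are disjoint and $\sum_t\|g_t\|_r<\infty$ for every $r$. Every finitely generated subgroup of $\cG(T)$ lies in the domain of some placement.

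\begin{lem}\label{transfer}
For $k\in\{2,3\}$, placements induce a well-defined homomorphism $\tr\colon H_k(\cG(T))\to H_k(\cG(S))$. It is compatible with composition of summable maps and additive over finite partitions of $T$. For a map that only lowers the weight, it is induced by the inclusion.
\end{lem}

\begin{proof}
Let $(w,a)$ and $(w',a')$ both apply to a cycle. Replace $w$ and $w'$ by their minimum $w$. By Lemma \ref{shift} for the weight $1/w$, we may assume that the class comes from a group $H'$ as above, supported in $K_\rho$ with $0<\rho\ll w$. Move the centres in three stages:
\[
(a_t,0)\longrightarrow(a_t,a_t')\longrightarrow(a_t',a_t')\longrightarrow(a_t',0).
\]
At each stage the $w_t$-neighbourhoods of the segments are disjoint. Divide each segment into equal steps of length between $3\rho_t$ and $6\rho_t$, or use one step if it is shorter, and put a copy at each division point. Translation by one step, cut off within the $w_t$-neighbourhood, has norms at most $C_r\rho_tw_t^{-r}$. The product of these maps over $T_s$ lies in $\cG(S)$. By \eqref{trick}, no stage changes the class.

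For the remaining statements, note that placements may be chosen so that their composite is a placement, and that $H_k(\cG(T'\sqcup T''))=H_k(\cG(T'))\oplus H_k(\cG(T''))$ by perfectness. For a change of weight, take $a=0$.
\end{proof}

In particular, terms of $\tr$ with opposite signs cancel whenever they are matched by a bijection over $S$: give both members of a matched pair the smaller of their weights.

\begin{defn}
A \emph{rapid chain} over $S$ is a family of infinite chains that can be written as $\sum_{t\in T_s}\pm\sigma_t$, with $T\to S$ summable and $(\sigma_t)$ negligible. It is \emph{thin} or \emph{pointlike} if $(\sigma_t)$ can be chosen so.
\end{defn}

A non-degenerate simplex of positive dimension is a face of only finitely many $\sigma_t$ in each fibre. So these sums make sense, and rapid chains form a complex.

\begin{prop}[Infinite iteration]\label{integral}
Let $k\in\{2,3\}$ and suppose that $H_{k-1}(\cG(S))=0$ for all $S$. Then there are homomorphisms $\int$ from rapid $k$-cycles over $S$ to $H_k(\cG(S))$ with the following properties.
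\begin{enumerate}
\item $\int$ vanishes on boundaries of rapid chains, and sends a cycle of $\cG(S)$ to its class.
\item If $T\to S$ is summable and $y$ is a rapid cycle over $T$, then $\int\sum_{t\in T_s}y_t=\tr\int y$.
\item If $k=3$, then $\gv(\int y)=\gv(y)$.
\item $\int\varphi y=\int y$ if $\varphi$ is a relatively compact family in $GL_2^+(\R)$, or a family of waves with negligible norms.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Thin cycles.} Let $y=\sum\pm\sigma_t$ be thin. Let $X$ consist of the faces of the $\sigma_t$, and give a face the largest weight of a $t$ in which it occurs. Weights do not decrease on passing to faces, so Construction \ref{contraction} gives a thin contraction $D$. Put $\int y=\tr[\pm\hat\sigma_t]$.

Let $D'$ be another contraction. By the hypothesis we can choose chains $D''$ of bounded mass with $\partial D''=D'-D$ in degree $k-2$. Then $F=D-D'-D''\partial$ sends $(k-1)$-simplices to cycles of bounded mass, and the two versions of $\hat\sigma$ differ by $F\partial\sigma$. These terms cancel in pairs under $\tr$, since $\partial y=0$. Cancellation also shows that $\int y$ is independent of the expression for $y$. Using a common contraction gives additivity and (1). Lemma \ref{transfer} gives (2). Property (3) holds because $\gv$ is additive under placement and the absolutely convergent sum $\sum\pm\gv(D\partial\sigma_t)$ vanishes. Conjugating $D$ and using Lemma \ref{shift} over $T$ gives $\int\delta_iy=\int y$.

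\emph{General cycles.} Put $\delta=\delta_1$. We need two facts. First, every rapid chain is $y'+(1-\delta)y''$ with $y'$ thin and $y''$ rapid. Indeed, choose integers $l_t\le\lambda(t)$ with $2^{-l_t}$ slow for the norms of $\sigma_t$, and write
\[
\sigma_t=\delta^{l_t}\sigma_t+(1-\delta)\sum_{i<l_t}\delta^i\sigma_t .
\]
Second, if $u$ is rapid and $(1-\delta)u=\sum\pm\sigma_t$ is thin, then $u$ is thin. Indeed, since supports are bounded, $u=\sum_t\sum_{i\geq0}\pm\delta^i\sigma_t$ coefficientwise. The width of $\delta^i\sigma_t$ is negligible for the summable weight $(i+1)\lambda(t)$. Give each term of $u$ the smaller of this weight and its original one.

Now let $y=y'+(1-\delta)y''$ be a cycle. By the second fact $\partial y''$ is thin, so a contraction gives a thin chain $b$ with $\partial b=\partial y''$. Thus
\begin{equation}\label{split}
y=y_0+(1-\delta)y_1,
\end{equation}
where $y_0=y'+(1-\delta)b$ is a thin cycle and $y_1=y''-b$ is a rapid cycle. Put $\int y=\int y_0$. By the second fact, two choices of $y_0$ differ by $1-\delta$ applied to a thin cycle, so this is well defined. Properties (1)--(3) and invariance under $\delta_1,\delta_2$ carry over.

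\emph{Invariance.} By Lemma \ref{G-perfect}, the proof of \eqref{split} also works for the scalar matrix $\delta=\delta_1\delta_2$, with $y_0$ pointlike. For linear $\varphi$ we may therefore assume that $y$ and $D$ are pointlike, and apply Lemma \ref{shift} to $[\hat\sigma_t]$. It remains to treat waves of the form $\gamma_0$. These preserve thinness and commute with $\delta_1$ and with placements, so $\int\gamma_0y=\gamma_{0*}\int y$. On the support of any given cycle of $\cG(S)$, the family $\gamma_0$ agrees with an element of $\cG(S)$, obtained by cutting it off at a slow width. So it acts trivially on $H_k(\cG(S))$.
\end{proof}

\subsection{Application to the plane}\label{ss:application}
The Newton iteration will leave error terms of the following kind.

\begin{defn}
A \emph{defect} over $T$ is a rapid $3$-cycle $\beta=\tilde\gamma\times m-(\gamma-1)c$, where:
\begin{itemize}
\item $m$ is a negligible family of $2$-cycles of bounded mass, and $c$ is rapid with $\partial c=m$;
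\item $\gamma$ is a family of waves with negligible norms;
\item $\tilde\gamma$ is a negligible family in $G$ that agrees with $\gamma$ within distance $1/\lambda$ of the support of $m$.
\end{itemize}
\end{defn}

\begin{lem}\label{defect}
If $H_2(\cG(S))=0$ for all $S$, then $\int\beta=0$ for every defect $\beta$.
\end{lem}

\begin{proof}
Choose a function that is slow for the terms of $\beta$. Then choose $w=2^{-l}$ on $T$ that dominates it on each fibre and is slow for $\gamma$, $\tilde\gamma$ and $m$. With $\delta=\delta_1\delta_2$, the cycle $\sum_{i<l}\delta^i\beta$ is rapid, so $\int\beta=\int\delta^l\beta$. After conjugating by $\delta^l$ we may thus assume that $m$ and $\tilde\gamma$ are pointlike. The norms of $\gamma$ and $\tilde\gamma$ are still $\ll w$, and these maps agree within distance $w/\lambda$ of the support of $m$.

By Lemma \ref{G-perfect}, $m=\partial c'$ with $c'$ pointlike and of bounded mass. Cut off $\gamma$ at a larger negligible radius to get $\gamma'\in\cG^\circ(T)$ that agrees with $\gamma$ within distance $w$ of the support of $c'$. Then
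\[
\beta=(\tilde\gamma\times m-\gamma'\times m)-\partial(\gamma'\times c')+(\gamma-1)(c'-c).
\]
Proposition \ref{integral} shows that $\int$ kills the last two terms. By \eqref{prism}, the first is homologous to $-\nu\times m$, where $\nu=\tilde\gamma^{-1}\gamma'$. By Lemma \ref{G-perfect}, applied at scale $w/2\lambda$, the family $\nu$ is a product of commutators of pointlike families supported away from $m$. So this cross product vanishes.
\end{proof}

In the next two statements, $\e^{-o(1)}$ denotes a function of $\e$ that is $O(\e^{-\eta})$ as $\e\to0$, for every $\eta>0$.

\begin{prop}\label{fill}
There is $a_0>0$ with the following property. Let $\e>0$ be a negligible function on $S$. Let $z$ be a family of $k$-cycles with uniformly bounded supports, mass at most $\e^{-o(1)}$, and $\|z\|_r=O(\e)$ for all $r$.
\begin{enumerate}
\item If $k=2$, then $z=\partial c$ for a rapid chain $c$ with $\gv(c)=O(\e^{a_0})$.
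\item If $k=3$ and $\gv(z)=0$, then $z=\partial B+\sum_{t\in T_s}\beta_t$, where $B$ is rapid, $T\to S$ is summable and $\beta$ is a defect over $T$.
\end{enumerate}
\end{prop}

\begin{prop}\label{approx}
For every $b\geq2$ there are $a>0$ and $3$-chains $z_p$, defined for small $p\in\R^2\smallsetminus0$, with uniformly bounded supports and mass at most $|p|^{-o(1)}$, such that for all $r$
\[
\|z_p\|_r=O(|p|^a),\qquad\|\partial z_p\|_r=O(|p|^b),\qquad\gv(z_p)=p+O(|p|^2).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{B}, assuming Propositions \ref{fill} and \ref{approx}]
Any cycle of $\cG(S)$ satisfies the size hypotheses of Proposition \ref{fill}, with $\e$ slow for its norms. Part (1) and Proposition \ref{integral} for $k=2$ give $H_2(\cG(S))=0$. Part (2), Proposition \ref{integral} for $k=3$ and Lemma \ref{defect} then show that
\begin{equation}\label{inj}
\gv\text{ is injective on }H_3(\cG(S))\text{ for every }S.
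\end{equation}

Give the small vectors $p$ the weight $\log(1/|p|)$, and take $b=\max(2,2/a_0)$. Filling $\partial z_p$ by Proposition \ref{fill}(1) turns $z_p$ into a rapid cycle $y_p$ with $\gv(y_p)=p+O(|p|^2)$. Set $y_0=0$, $p_0=p$ and $p_{l+1}=p_l-\gv(y_{p_l})$. The weights of the $p_l$ grow geometrically, so $\sum_ly_{p_l}$ is a rapid cycle with $\gv=p$. Applying $\int$, we get a thin family of cycles $\zeta(p)$ of bounded mass with $\gv(\zeta(p))=p$. Put $\zeta(0)=0$. By \eqref{inj} over the set of pairs, $\zeta(p)+\zeta(p')-\zeta(p+p')$ bounds in $G$ for all small $p,p'$. So $\zeta$ extends to a homomorphism $\R^2\to H_3(G)$ with $\gv\circ\zeta=\id$.

Finally, take a class in $H_k(G)$ with $1\le k\le3$. For each $l$, represent it by a cycle $z_l$ supported in $K_{2^{-l}}$ with $\|z_l\|_l\le2^{-l}$. The faces of the simplices of $z_l$, with weight $l$, form a thin family, so they have a contraction $D$. If $k\le2$, then $z_l=\partial Dz_l$ for large $l$. If $k=3$, then $z_l=\sum\pm\hat\sigma$. Apply \eqref{inj} with the weight $\min(l,\log(1/|\gv\hat\sigma|))$. For large $l$, every $\hat\sigma$ is homologous to $\zeta(\gv\hat\sigma)$. Hence $\zeta$ is surjective.
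\end{proof}

\section{The Newton iteration}\label{s:newton}

In this section we reduce Proposition \ref{fill} to a statement about one step, Proposition \ref{step}.

\subsection{States and steps}

\begin{defn}
A \emph{state} consists of a $3$-chain $z$ and a finite list of pairs $(\gamma,m_\gamma)$, each a wave and a $2$-cycle, such that
\[
\partial z+\sum(\gamma-1)m_\gamma=0,\qquad\gv(z)+\sum\gv(\gamma\times m_\gamma)=0 .
\]
It has \emph{radius} $L$ if $z$ is supported in $K_L$, each $m_\gamma$ is supported in $K_{L-|\gamma|_0}$, and $|\gamma|_0\le L/2$. Its mass is the total mass of its chains; pairs with $m_\gamma=0$ are discarded.

A \emph{step} consists of decompositions
\begin{equation}\label{stepeq}
m_\gamma=\partial c_\gamma+m_\gamma',\qquad z+\sum_{\text{old}}(\gamma-1)c_\gamma=\partial B+z'+\sum_{\text{new}}\tilde\gamma\times m_\gamma' .
\end{equation}
The last sum runs over a list of new pairs $(\gamma,m'_\gamma)$, each with a \emph{cut-off} $\tilde\gamma\in G$ that agrees with $\gamma$ within distance $1$ of the support of $m_\gamma'$.
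\end{defn}

By the prism formula and \S\ref{ss:gv}, the chain $z'$ and all the old and new pairs $(\gamma,m_\gamma')$ again form a state.

Let $\mathcal S$ be convolution with a real Schwartz function whose Fourier transform is $1$ near $0$. Then $\|\mathcal Sv\|_r\le C_r|v|_0$ and $\|v-\mathcal Sv\|_r\le C_r|v|_r$. For a state, let $t_r$ be the maximum of $\|v-\mathcal Sv\|_r$ over the edges $\id+v$ of its chains.

\begin{prop}\label{step}
There are positive constants $a,\eta,C,C_r$ and a function $R(\e)=\e^{-o(1)}$ with the following property. Let $\e<\eta$, $L\geq2$, $\mu\geq1$ and $L\mu\le\e^{-\eta}$. Consider a state of radius $L$ and mass at most $\mu$. Suppose that its waves have frequency at most $1$ and $|\gamma|_1\le\frac1{100}$, that its chains have $\|\cdot\|_0\le\e^{1/2}$, and that $t_5\le\e^{200}$. Put $M_r=\max(1,\e^{-200}t_r)$. Then there is a step such that:
\begin{enumerate}
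\item the chains $B,z',c_\gamma,m_\gamma'$ have total mass at most $\mu(LR)^C$, support in $K_{L+C}$, and norms at most $C_r\e^aM_r$;
\item the new state has radius $L+C$, and its chains have $\|\cdot\|_5\le\e^2$;
\item in each new pair, $m_\gamma'$ has mass at most $C$, the frequency of $\gamma$ is at most $R$, and $\gamma$ and $\tilde\gamma$ have norms at most $C_r\e^a$, with $\tilde\gamma$ supported in $K_{L+C}$.
\end{enumerate}
\end{prop}

No derivatives are lost here: the bound on the $r$-th norm involves only $t_r$.

\subsection{Convergence}

\begin{proof}[Proof of Proposition \ref{fill}, assuming Proposition \ref{step}]
For $k=3$, start from the state $z$ with no pairs. For $k=2$, start from the zero $3$-chain and the single pair $(\id,z)$. Put $\e_j=\e^{2^j}$. At stage $j$ we dilate by a factor $\Theta_j$, perform a step with parameter $\e_j$, and dilate back. We take
\[
\Theta_{-1}=1,\qquad\Theta_j=\Theta_{j-1}\,\e_j^{-\vartheta(\e_j)},
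\]
where $\vartheta$ is a non-decreasing function tending to $0$ at $0$. We require $\e^{-\vartheta(\e)}\geq2+R(\sqrt\e)$, and one further condition below.

The growth of $\Theta_j$ makes all old frequencies at most $1$. It also keeps the supports bounded in the original coordinates, since they grow by $C/\Theta_j$ at stage $j$. We have
\[
\frac{\log\Theta_j}{\log(1/\e_j)}=\sum_{i\le j}2^{i-j}\vartheta(\e_i),
\]
so $\Theta_j\le\e_j^{-o(1)}$ uniformly. The mass bounds $\mu_{j+1}=\mu_j(C\Theta_jR(\e_j))^C$ are at most $\e_j^{-o(1)}$ for the same reason. Thus, for small $\e$, all hypotheses of Proposition \ref{step} persist except possibly the one on $t_5$.

Let $n_{j,r}$ be the maximum of $|\cdot|_r$ on the chains of the $j$-th state, in the original coordinates. Dilating by $\Theta$ multiplies $|\cdot|_r$ by $\Theta^{1-r}$. So at stage $j$ we have $t_r\le C_r\Theta_j^{1-r}n_{j,r}$, and all chains produced satisfy
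\begin{equation}\label{high}
|\cdot|_r\le C_r(\Theta_j^r+\e_j^{-200}n_{j,r})
\end{equation}
in the original coordinates. These constants do not depend on $\vartheta$. By induction,
\[
n_{j,r}\le(2C_r)^{j+1}\e_j^{-200}\Theta_{j-1}^r .
\]
For any $q\geq5$ it follows that at stage $j$
\[
t_5\le t_q\le(2C_q)^{j+2}\,\Theta_j\,\e_j^{\,q\vartheta(\e_j)-200}.
\]
Since $2^j\le\log(1/\e_j)$, there is an integer function $q(\e)\to\infty$ such that $(2C_q)^{j+2}\le\e_j^{-1}$ for $q=q(\e_j)$. Our further condition is $\vartheta\geq402/q$. It gives $t_5\le\e_j^{200}$, so the iteration continues for ever.

For each $r$, the bound \eqref{high} is $O(\e_j^{-401})$, while the $C^0$ norms are $O(\e_j^a)$. By \eqref{interp}, all chains produced at stage $j$ have all norms $O(\e_j^{a/2})$. The same holds for the new waves and their cut-offs. Give the terms of stage $j$ the weight $\lambda\,2^j\Theta_j\mu_{j+1}$. They are then negligible and summable over $S$. The terms descending from a given wave are also summable over that wave.

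For $k=2$, the sum of the $c_\gamma$ over all stages is the required chain, and we may take $a_0=a/4$. For $k=3$, let $T$ index the waves that are created. Summing the second equation of \eqref{stepeq} over all stages gives
\[
z=\partial\sum_jB_j+\sum_\gamma\Bigl(\tilde\gamma\times m_\gamma-(\gamma-1)\sum_jc_{\gamma,j}\Bigr),
\]
where $m_\gamma=\partial\sum_jc_{\gamma,j}$ is the cycle created with $\gamma$. The bracketed terms form a defect over $T$.
\end{proof}

\section{Proof of the Newton step}\label{s:step}

We perform the step on all its possible inputs at once. This turns the estimates into statements about the homology of groups and Lie algebras.

Let $\Omega$ be a set with functions $\e\in(0,1)$, $L,\mu\geq1$ and $1=M_0=\cdots=M_5\le M_6\le\cdots$. We take germs along the sets
\[
\Omega_\eta=\{\e<\eta,\ L\mu\le\e^{-\eta}\},\qquad\eta\to0 .
\]
Estimates on a germ must hold for all $r$ on a single $\Omega_\eta$. Any power of $L\mu$ is absorbed by an arbitrarily small power of $\e$.

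We say \emph{few} for ``at most $(LR)^C$, for some $C$ and some $R=\e^{-o(1)}$''. A \emph{covering} is a map $\Omega'\to\Omega$ whose fibres have at most $\mu(LR)^C$ elements; it carries the pulled-back functions. For $b\geq0$, let $N_b$ be the group of germs of families in $G$ that are supported in $K_{L+C}$ and satisfy
\[
\|g\|_r\le C_r\e^aM_r\quad\text{for some }a>b .
\]
Let $\Gamma_b\subset N_b$ be defined in the same way without the factor $M_r$, and let $\fg_b$ be the corresponding space of vector fields. Put
\[
\Gamma=\Gamma_0,\quad\fg=\fg_0,\quad P_b=\Gamma N_b,\quad Q_b=\Gamma/\Gamma_b,\quad\fq_b=\fg/\fg_b .
\]
By \eqref{conj}, $\Gamma$ normalises $N_b$ and $\Gamma_b$. By \eqref{interp}, $\Gamma\cap N_b=\Gamma_b$. Hence $P_b/N_b=Q_b$. Lie algebras, their exterior powers and their homology are taken \emph{over $\Q$}, with no topology.

\subsection{The Lie algebra in degrees one and two}

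\begin{lem}\label{lie}
We have $H_1(\fq_b)=H_2(\fq_b)=0$. Moreover, fix $0<a<1$ and $C$, and let $\fe\subset\fg_a$ consist of the fields supported in $K_{L+C}$. There is a linear map $h\colon\Lambda^2\fe\to\Lambda^3\fg$, natural in coverings of $\Omega$, such that:
\begin{enumerate}
\item $\partial h\partial=\partial$ on $\Lambda^3\fe$;
\item $h(u\wedge v)$ vanishes in $\Lambda^3\fq_b$ if $u\in\fg_{b+1}$;
\item $\omega h$ is given by real bilinear forms bounded by $\e^{-2}\|u\|_r\|v\|_r$, for some fixed $r$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\tau$ denote a positive power of $\e$. Finitely many elements of $\fg_b$ can always be divided by $\tau^3$ if this power is small enough. If $X$ is a polynomial field with rational coefficients and $\chi$ is a cut-off equal to $1$ on a large enough $K_{L+C}$, then $\tau\chi X\in\fg$ acts on given elements as $\tau\ad X$.

Let $x$ be either coordinate, and put $L_f=\ad(f(x)\partial_x)$. This acts as $f\partial_x-f'$ on the $x$-component of a field, and as $f\partial_x$ on the other component. Hence
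\[
Z(f,g)=L_{x^2f}L_g-2L_{xf}L_{xg}+L_fL_{x^2g}
\]
is multiplication by $-4fg$ on the $x$-component and zero on the other. Taking $f=g=1$ shows that $[\fg,\fg_b]=\fg_b$.

\emph{Every invariant bilinear form on $\fg$ vanishes.} Here forms take values in any rational vector space. The adjoint of $\tau^2Z(f,g)$ is $\tau^2Z(g,f)$. So the two components are orthogonal, and on the $x$-component the operators $\tau^2x$ and all positive powers of $\e$ are self-adjoint. The adjoint of $\tau^3L_x=(\tau^2x)(\tau\partial_x)-\tau^3$ is therefore $-\tau^3(x\partial_x+2)$. By invariance it is also $-\tau^3(x\partial_x-1)$. So the image of $3\tau^3$ is null for the form, and the form vanishes.

\emph{Every $2$-cocycle $c$ on $\fg$ is a coboundary.} The form $c(\tau u,v)-c(u,\tau v)$ is symmetric. Subtracting the cocycle identities for $(\tau u,v,w)$ and $(u,\tau v,w)$ shows that it is invariant, so it is zero. Also $c(u,v)=0$ if $u$ vanishes within distance $1$ of a square supporting $v$, because $v$ is a sum of brackets of fields commuting with $u$. We may therefore define $c(X,v)=c(\tau\chi X,\tau^{-1}v)$ for polynomial $X$. The cocycle identity continues to hold with one or two polynomial arguments.

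We use the Poincar\'e lemma with supports in a square. Its standard homotopy operators have norms polynomial in $L$, so it holds in $\fg$. If $\partial_1v_1+\partial_2v_2=0$, then $(v_1,v_2)=(\partial_2w,-\partial_1w)$, so $c(\partial_1,v_1)+c(\partial_2,v_2)=0$. After subtracting a coboundary we may thus assume that $c(\partial_i,\cdot)=0$. For the Euler field $E$, the value $c(E,v)$ now depends only on $\int v$. Since $\int[E,v]=-3\int v$, subtracting a further coboundary gives $c(E,\cdot)=0$ as well.

We show that $c(X,\cdot)=0$ for $X$ homogeneous of degree $d$, by induction on $d$. The inductive hypothesis gives $c(X,\partial_iv)=0$, so $c(X,v)$ depends only on $\int v$. Invariance under $E$ gives $(d-4)c(X,v)=0$. For $d=4$ we have invariance under all linear fields. Fourth powers span the quartics, so after a rational change of coordinates we may take $X=x_1^4\partial_i$ and $v=f\partial_j$. Invariance under $x_2\partial_2$ then gives $(1+\delta_{i2}+\delta_{j2})c(X,v)=0$. This completes the induction. It follows that $c$ is invariant under every $\tau\ad X$. Only these operators were used in the argument for invariant forms, so $c=0$.

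Thus $H_1(\fg)=H_2(\fg)=0$, and the five-term exact sequence gives the same for $\fq_b$.

\emph{Construction of $h$.} Consider germs of families of operators $A(u,v)$, taking fields supported in $K_{L+C}$ to fields supported in some $K_{L+C'}$. Require that $A$ be constant or real linear in each argument, with the norm $\|\cdot\|_r$ of its value bounded by $C_r\e^{a'}$ times the norms $\|\cdot\|_{r+C'}$ of the arguments it depends on, for some $a'>0$. These operators span a bigraded Lie algebra, in which we set brackets of degree two in either argument equal to zero. It is closed under all the operations used above, so its $H_1$ and $H_2$ also vanish.

Apply this to the operators $\e^au$ and $\e^av$, take homogeneous components, and evaluate at $(\e^{-a}u,\e^{-a}v)$. We obtain finite formulas $h_1(u)$ and $h(u,v)$, linear and bilinear respectively, with
\[
\partial h_1(u)=u,\qquad\partial h(u,v)=u\wedge v-h_1\partial(u\wedge v).
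\]
Antisymmetrise $h$. Then (1) follows from this identity, and (2) and (3) from the bounds on the operators.
\end{proof}

\subsection{The Lie algebra in degree three}
For $q\geq1$ let $V_q^{(b)}$ be the completed version of $\Lambda^q\fg$. Its elements are germs of families of alternating smooth maps $(\R^2)^q\to(\R^2)^{\otimes q}$, supported in $K_{L+C}^q$, with all derivatives $O(\e^a)$ for some $a>b$. The Chevalley--Eilenberg differential and $\omega$ extend to $V^{(b)}$. Let $\mathfrak m_b$ be the space of germs of functions $\Omega\to\R$ that are $O(\e^a)$ for some $a>b$.

\begin{lem}\label{GF}
We have $H_1(V^{(b)})=H_2(V^{(b)})=0$, and $\omega\colon H_3(V^{(b)})\to\mathfrak m_b\oplus\mathfrak m_b$ is an isomorphism.
\end{lem}

\begin{proof}
This is the diagonal filtration argument of Gelfand and Fuks \cite[\S2.4]{Fu}. We repeat it to see that it respects the bounds. Let $F^p$ be the subcomplex of chains that vanish to infinite order on tuples with at most $p$ distinct points. Then $F^0=V^{(b)}$, and $F^p$ is zero in degrees at most $p$. Let $\widehat\Lambda$ be the completed chain complex of $W$ in positive degrees.

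Taking Taylor series sends $F^{p-1}/F^p$ to smooth functions of $(y_1,\ldots,y_p)\in(\R^2)^p$ with values in $\widehat\Lambda^{\widehat\otimes p}$. These functions are equivariant under permutations and vanish to infinite order where two $y_i$ meet. They lie in the kernel of
\[
\nabla=d-\sum dy_{i,\nu}\,\partial_\nu^{(i)},
\]
where $\partial_\nu^{(i)}$ is the action of the constant field $\partial_\nu$ on the $i$-th factor. Conversely, such a function defines a Whitney field on a finite union of linear subspaces, since it is flat on their intersections. Bounded sets of Whitney fields have bounded extensions, supported within distance $1$. So every such family, with the required bounds on each Taylor coefficient, comes from $F^{p-1}$.

The kernel of $\nabla$ is resolved by the complex of differential forms in $y$ with the same conditions. This is the formal Poincar\'e lemma. Its homotopy is a differential operator on each Taylor coefficient, so it preserves flatness and bounds. The complex $\widehat\Lambda$ is a product over weights of complexes of finite type, so it retracts continuously onto its homology, which begins in degree $5$. Forms have degree at most $2p$. Hence $F^{p-1}/F^p$ has no homology below degree $5p-2p=3p$.

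Only $p=1$ contributes in degree $3$. It gives $H_5(\widehat\Lambda)$ tensored with the $2$-forms modulo exact forms. By the Poincar\'e lemma, integration identifies the latter with $\mathfrak m_b$. To identify the resulting map with $\omega$, insert $2-l$ copies of $\sum dy_\nu\partial_\nu$ into $\omega_0$, divide by $(2-l)!$, evaluate on $l$-forms and integrate. By the Cartan formula and Stokes' theorem this defines a cocycle on the total complex. Up to sign it is $\omega$ for $l=0$ and the isomorphism just described for $l=2$.
\end{proof}

\subsection{From the Lie algebra to the group}
We use the following form of Nomizu's theorem \cite{No}; see \cite[\S8]{Su} and \cite{BG}. Let $\fq$ be a finite-dimensional nilpotent rational Lie algebra. The polynomial flat $\fq$-valued $1$-forms $\alpha$ on simplices form a classifying space for the Malcev group $\exp\fq$. The map $\alpha\mapsto\frac1{k!}\int_{\Delta^k}\alpha^k$ identifies its integral homology with $H_k(\fq)$ for $k>0$. By passing to colimits, the same holds for locally nilpotent $\fq$.

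\begin{lem}\label{nomizu}
We have $H_1(Q_b)=H_2(Q_b)=0$ and a natural isomorphism $H_3(Q_b)\cong H_3(\fq_b)$. It takes $\gv$ to $\omega$, both read modulo $\mathfrak m_b$.
\end{lem}

\begin{proof}
Any finite subset of $\fg$ is $O(\e^a)$ for some $a>0$. Expressions in it of order greater than $b/a$ lie in $\fg_b$, and so do the corresponding Taylor remainders. Thus $\fq_b$ is locally nilpotent. Moreover, modulo $\fg_b$, composition, inversion and time-one flows are given by finitely many terms of their formal expansions. By \eqref{conj}, congruence modulo $\Gamma_b$ is the same as congruence modulo $\fg_b$. So $Q_b=\exp\fq_b$ by the Baker--Campbell--Hausdorff formula. Likewise, the forms $\alpha_\sigma$ of \S\ref{ss:gv} reduce to polynomial flat $\fq_b$-valued forms whose holonomies are the edges of $\sigma$. Now apply Nomizu's theorem and Lemma \ref{lie}.
\end{proof}

\begin{lem}\label{HS}
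We have $H_1(P_b,N_b)=0$, and $H_2(P_b,N_b)\to H_2(P_{b/2},N_{b/2})$ is zero. The image in $H_3(Q_{b/2})$ of any class in $H_3(Q_b)$ lifts to $H_3(P_{b/2},N_{b/2})$. In $H_3(P_{b/4},N_{b/4})$, any two lifts differ by a sum of prisms $\gamma\times m$, with $\gamma\in\Gamma$ and $m$ a $2$-cycle of $N_{b/4}$.
\end{lem}

\begin{proof}
Consider the Serre spectral sequence relative to the fibre,
\[
E^2_{ij}=H_i(BQ_b,*\,;H_j(N_b))\Longrightarrow H_{i+j}(P_b,N_b).
\]
The column $i=0$ vanishes, as do $E^2_{10}$ and $E^2_{20}$. If $\|g\|_r\le C_r\e^aM_r$, then Proposition \ref{perfect} with $n=\lceil\e^{-a/2}\rceil$ applies to $g$. It shows that $N_b\subset[N_{b/2},N_{b/2}]$. So halving $b$ induces zero on the row $j=1$. This kills $E_{11}$, which is the only contribution to $H_2$ and the only target of a differential from $E_{30}$. It also kills $E_{21}$. The remaining ambiguity in a lift comes from $E_{12}$, which is generated by the prisms.
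\end{proof}

\subsection{Fourier expansions}

\begin{lem}\label{fourier}
Let $0<a<1\le b$, and let $v\in\fg_a$ be a family over a covering, supported in $K_{L+C}$. Then
\[
v\equiv\sum_\alpha s_\alpha f_\alpha\pmod{\fg_b},\qquad|s_\alpha|\le1 .
\]
Here the $f_\alpha$ are few in number, depend only on the point of $\Omega$, and satisfy $\sum\|f_\alpha\|_r\le C_r\e^{a'}$ for some $a'>a$. Each is $\chi\cdot(\gamma_\alpha-\id)$, where $\gamma_\alpha$ is a wave of frequency at most $\e^{-o(1)}$ and amplitude at least $\e^{b+2}$. The cut-off $\chi$ equals $1$ on $K_{L+C}$ and is supported in $K_{L+C+1}$.
\end{lem}

\begin{proof}
Expand $v$ in a real Fourier series of period $2(L+C+2)$ and multiply by $\chi$. For a mode whose wave vector is $\xi n$, with $n$ a unit vector, expand the coefficient in the basis $n\pm n^\perp$. Each term is then the displacement of a wave of frequency $\xi$. For some $a''\in(a,1)$ the coefficients are bounded by $\e^{a''}t(\xi)$, where $t(\xi)=\inf_rC_r(1+\xi)^{-r}$. Take this bound as the amplitude of $\gamma_\alpha$, and keep the modes with $t(\xi)\geq\e^{b+1}$. These have $\xi\le\inf_r(C_r\e^{-b-1})^{1/r}=\e^{-o(1)}$. The other modes sum to an element of $\fg_b$, since every positive power of $t$ decays rapidly.
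\end{proof}

The same expansion works in $q$ variables. If we share each coefficient equally among the $q$ factors, it shows that modulo any $V^{(b)}$ an element of $V_q^{(0)}$ is a sum of few products $u_1\wedge\cdots\wedge u_q$, with the $u_i$ uniformly in $\fg$.

\begin{lem}\label{waves}
Given $\gamma\in\Gamma$ and $C$, we can write $\gamma=\tilde\gamma_1\cdots\tilde\gamma_n\nu$ with few factors, $\nu\in\Gamma_2$, and all partial products uniformly in $\Gamma$. Each $\tilde\gamma_i$ agrees on $K_{L+C}$ with a wave of frequency at most $\e^{-o(1)}$ and norms $O(\e^a)$, for some $a>0$.
\end{lem}

\begin{proof}
Enlarge $C$ if necessary and apply Lemma \ref{fourier}, with $b=2$, to $\gamma-\id$. If $\gamma\in\Gamma_a$ with $a\le2$, the proof gives $\sum\|s_\alpha f_\alpha\|_r=O(\e^{a'})$ with $a'>a$, whether or not $a<1$. The product of the maps $\id+s_\alpha f_\alpha$ differs from $\id+\sum s_\alpha f_\alpha$ by a term quadratic in these sums. Dividing $\gamma$ by this product therefore leaves an element of $\Gamma_{\min(2a,2)}$. Repeat finitely many times.
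\end{proof}

We next add up many cycles at once. Let $\cH$ be the group of fibrewise sums, over coverings, of $3$-chains in $P_2$, modulo such sums of
\begin{itemize}
\item boundaries of $4$-simplices in $P_2$;
\item $3$-simplices in $N_2$;
\item prisms $\gamma\times m$, with $\gamma\in\Gamma$ and $m$ a $2$-cycle of $N_2$.
\end{itemize}
For each covering $\Omega'$, Lemmas \ref{nomizu} and \ref{HS} give a homomorphism $H_3(\fq_8(\Omega'))\to\cH$, by lifting and summing over fibres. We denote it by a summation sign. It is additive over finite partitions of $\Omega'$ and invariant under bijections over $\Omega$.

\begin{lem}\label{collect}
Let $x\in\Lambda^3\fg(\Omega')$ be a cycle modulo $\fg_{48}$. If the fibrewise sum of $\omega(x)$ is $O(\e^{47})$, then $\sum[x]=0$ in $\cH$.
\end{lem}

\begin{proof}
The fibrewise sum of $x$ defines an element of $V_3^{(0)}$, with boundary in $V^{(44)}$ and with $\omega$-value in $\mathfrak m_{44}\oplus\mathfrak m_{44}$. By Lemma \ref{GF} it is a boundary $\partial y$ modulo $V^{(44)}$. Expand $y$ into few products and subtract their boundaries from $x$, enlarging $\Omega'$. This does not change $\sum[x]$. So we may assume that the fibrewise sum of $x$ lies in $V^{(44)}$.

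Choose $\fe$ as in Lemma \ref{lie}, containing all factors of $x$ and the fields $f_\alpha$ that Lemma \ref{fourier} provides for them with $b=9$. For $u,v,w\in\fe$ put
\[
\theta(u,v,w)=[(1-h\partial)(u\wedge v\wedge w)]\in H_3(\fq_8).
\]
This is alternating, additive in each variable and natural in coverings. It vanishes if an argument lies in $\fg_9$. By Lemma \ref{lie}(2), we have $\theta(x)=[x]$.

After summation in $\cH$, we may apply additivity to sums of few terms: apply it to the family of partial sums and cancel the intermediate terms. We may also move a real factor $s$ with $|s|\le1$ from one argument of $\theta$ to another. Indeed, up to an error in $\fg_9$, we can replace $s$ by $O(\log(1/\e))$ binary digits. Moving a digit $2^{-i}$ takes $i$ uses of $\theta(u,2v,w)=\theta(2u,v,w)$.

Expanding and collecting terms now gives
\[
\sum[x]=\sum_{\alpha_1<\alpha_2<\alpha_3}\theta(s_{\alpha_1\alpha_2\alpha_3}f_{\alpha_1},f_{\alpha_2},f_{\alpha_3})\quad\text{in }\cH .
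\]
Here $s_{\alpha_1\alpha_2\alpha_3}$, multiplied by the three amplitudes, is a Fourier coefficient of the fibrewise sum of $x$. That coefficient is $O(\e^{44})$ and each amplitude is at least $\e^{11}$. So $s_{\alpha_1\alpha_2\alpha_3}=O(\e^{11})$, and every term vanishes.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Proposition \ref{step}]
Let $\Omega$ be the set of all inputs, ignoring the conditions that involve $\eta$. An edge $g=\id+v$ of one of the chains differs from $\id+\chi\mathcal Sv\in\Gamma$ by $\chi(v-\mathcal Sv)$, where $\chi$ is a cut-off equal to $1$ on the relevant square. This difference has norms at most $C_r\e^{200}M_r$. By \eqref{conj}, all the chains are in $P_{192}$.

By Lemma \ref{HS}, Construction \ref{contraction} applies to relative chains. It gives a contraction $D$ in degrees one and two, from $(P_{2b},N_{2b})$ to $(P_b,N_b)$. We may take $D=0$ on any prescribed subcomplex in $N_{2b}$.

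First apply this to the $m_\gamma$, over the set of pairs and with $L-|\gamma|_0$ in place of $L$. With $c_\gamma=Dm_\gamma$ we obtain $m_\gamma=\partial c_\gamma+m_\gamma'$, where $c_\gamma$ is in $P_{96}$ and $m_\gamma'$ is in $N_{96}$. By \eqref{conj}, conjugation by the old waves preserves the estimates. So
\[
z^+=z+\sum(\gamma-1)c_\gamma
\]
is a chain in $P_{96}$ of mass $O(\mu)$. Its boundary $-\sum(\gamma-1)m_\gamma'$ is in $N_{96}$, and
\[
\gv(z^+)=-\sum\gv(\gamma\times m_\gamma')=O(\e^{96}).
\]

Now take a contraction that vanishes on the simplices of $\partial z^+$ and their faces. Then $z^+=\sum\pm\hat\sigma$ is a sum, over a covering, of relative cycles of $(P_{48},N_{48})$. Represent their images in $H_3(\fq_{48})$ by $x\in\Lambda^3\fg$. By Lemma \ref{nomizu} and the Lipschitz property of $\gv$, the fibrewise sum of $\omega(x)$ is $\gv(z^+)+O(\e^{48})$. Lemma \ref{collect} gives $z^+=0$ in $\cH$. That is,
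\[
z^+=\partial B+z'+\sum\gamma\times m,
\]
with $B$ in $P_2$, the chains $z'$ and $m$ in $N_2$, and $\gamma\in\Gamma$.

Factor each of these $\gamma$ by Lemma \ref{waves}. Choose the square so large that it contains the $1$-neighbourhoods of the supports of the conjugates of $m$ by the partial products; this is possible because those products move points by less than $1$. Expand the prisms by \eqref{prism}. The term $\nu\times m$ is absorbed in $z'$, and the boundaries in $\partial B$. The remaining terms give the new pairs.

All these identities and estimates hold on some $\Omega_\eta$, and the masses have been multiplied by a factor of the form $(LR)^C$. Membership of $P_2$, $N_2$ and $\Gamma$ gives the estimates (1), (2) and (3), after decreasing $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
Let $\Omega$ be the set of small $p\neq0$, with $\e=|p|$ and $L=\mu=M_r=1$. By Lemma \ref{GF} there is a cycle in $V_3^{(0)}$ with $\omega$-value $p$. Modulo $V^{(5)}$, write it as a sum of few products $x_i$. The chains $x_i-h\partial x_i$ are cycles. By Lemma \ref{lie}(3) and Fourier expansion, $\omega h$ extends to $V_2$ with bound $C\e^{-2}$ for some $C^r$ norm. So the $\omega$-values of these cycles sum to $p+O(\e^2)$. By Lemmas \ref{nomizu} and \ref{HS}, their classes in $H_3(\fq_b)$ lift to relative cycles of $(\Gamma,\Gamma_b)$. Let $z_p$ be the sum of the lifts.
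\end{proof}

\appendix
\section{Small commutators}\label{app}

The fixed point argument below is a variant of those of Mather \cite{Ma74} and Epstein \cite{Ep}. We include it because we need both entries of each commutator to be small, with no loss of derivatives.

\begin{proof}[Proof of Proposition \ref{perfect}]
Let $\chi\geq0$ be supported in $K_1$, with $\sum_{k\in\Z^2}\chi(x-k)=1$. Given $\id+v$ and a finite partition of unity $(\chi_i)$ on its support, put $f_i=\id+\sum_{j\le i}\chi_jv$. If $v$ is $C^1$-small, then $\id+v$ is the product of the \emph{fragments} $f_{i-1}^{-1}f_i$, each supported in the support of $\chi_iv$.

Suppose first that $g$ is supported in $K_1$. For a small $w=\id+v$ supported in $K_1$, define $\Psi(w)$ as follows. Let $A$ be the dilation by $\frac12$, and put
\[
w'=w\,[A,\ \id+\tfrac87(\textstyle\int v)\chi].
\]
The part $v'$ of $w'-\id$ that is linear in $v$ has integral zero. Conjugate $w'$ by the dilation by a large integer $N$. Cut the result into $(2N+1)^2$ fragments using the functions $\chi(x-k)$. Translate each fragment back to $K_1$, and let $\Psi(w)$ be their product.

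The linear part of $\Psi$ is $\chi(x)\sum_kNv'((x+k)/N)$. This sum is periodic with mean zero, so its $C^4$ norm is controlled by its fourth derivative, which is at most $CN^{-1}\|v\|_4$. For large $N$, Taylor's formula therefore gives
\[
\|g\Psi(w)\|_4\le\tfrac14\|w\|_4+C(\|g\|_5+\|w\|_5^2).
\]
Now let $r\geq5$, and suppose that $\|w\|_2$ and $\|g\|_2$ are small in terms of $N$ alone. The terms of $D^r(g\Psi(w))$ that contain $D^rv$ are bounded in total by $2(2N+1)^24^rN^{1-r}|w|_r$. For large $N$ this is at most $\frac12|w|_r$, simultaneously for all $r\geq5$. Interpolating the other terms between $C^2$ and $C^{r-1}$ gives
\[
|g\Psi(w)|_r\le\tfrac12|w|_r+C_r(\|w\|_{r-1}+\|g\|_r).
\]
Set $b_4=4C\|g\|_5$ and $b_r=2C_r(b_{r-1}+\|g\|_r)$, with $C_r\geq1$. For small $\|g\|_5$, the continuous map $w\mapsto g\Psi(w)$ preserves the set of $w$ supported in $K_1$ with $\|w\|_4\le b_4$ and $|w|_r\le b_r$ for all $r\geq5$. This set is convex and compact in the $C^\infty$ topology. By the Schauder--Tychonoff theorem it contains a fixed point $w$.

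Thus $g=w\Psi(w)^{-1}$ is a word of bounded length in conjugates $Uh^{\pm1}U^{-1}$. Here $U$ belongs to a fixed finite set of dilations and translations, $\|h\|_r\le C_r\|g\|_r$ for $r\geq5$, and each $h$ has total exponent zero. Reordering such a word costs boundedly many commutators with the required bounds. So it suffices to treat $UhU^{-1}h^{-1}$.

Replace $U$ by the time-one map of a fixed compactly supported field that agrees with it on the relevant square. Let $u$ be the time-$\frac1n$ map, and put $h_i=u^ihu^{-i}$ and $H=h_{n-1}\cdots h_0$. Then $\|u\|_r\le C_r/n$, and $\|H\|_r\le C_rn\|h\|_r$ by \eqref{comp}. Since $uHu^{-1}=h_nHh^{-1}$, we have
\[
UhU^{-1}h^{-1}=[u,H]\,[H,h].
\]
This proves the proposition for $g$ supported in $K_1$, with all supports in a fixed square $K_C$.

For general $g$, fragment it using the sums of the $\chi(x-k)$ over the cosets of $l\Z^2$, for a fixed $l>2C$. Each fragment is a product of pieces supported in squares $k+K_1$. Apply the previous case to the non-trivial pieces. The squares $k+K_C$ for one coset are disjoint, so the commutators for its pieces combine entry by entry.
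\end{proof}

\end{document}
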